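\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dbar}{\bar{\partial}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Rakhmanov's Theorem on Rectifiable Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

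\begin{document}
\maketitle

\begin{abstract}
We prove Rakhmanov's theorem on ratio asymptotics of orthogonal polynomials for every rectifiable Jordan curve and arc. More generally, it holds on every continuum with connected complement and boundary of finite length, and isolated mass points outside the continuum are allowed. We also obtain ratio asymptotics for the Bergman polynomials of an arbitrary bounded domain. Applications are given to traces of semicommutators, Hessenberg matrices and zeros.
\end{abstract}

\section{Introduction}

Let $\mu$ be a finite positive measure on $\CC$ with compact infinite support, and let $p_n(z)=\kappa_nz^n+\cdots$, $\kappa_n>0$, be its orthonormal polynomials. Put $a_n=\kappa_{n-1}/\kappa_n$. A basic theorem of Rakhmanov \cite{R1,R2} (see also \cite{MNT}) states that if $\mu$ lives on the unit circle $\TT$ and its absolutely continuous part has positive density almost everywhere, then
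\begin{equation}\label{eq:rak}
a_n\to1,\qquad \frac{p_{n+1}(z)}{p_n(z)}\to z\quad(|z|>1).
\end{equation}
The analogous statement holds on an interval, where Denisov \cite{De} showed that isolated real mass points may be added. Circular arcs were treated in \cite{BL}. For finite unions of intervals and more general real sets see \cite{DKS,Rem}, and for subsets of the circle see \cite{BRZ}.

These results rest on the three-term recurrence or on Szeg\H{o}'s recurrence. A measure on another curve generally satisfies no such relation. There the classical theory \cite{Sz,Wi,Ka} assumes the much stronger Szeg\H{o} condition, that the logarithm of the density be integrable. Without it, Simanek \cite{Si} obtained ratio asymptotics along a sequence of density one for regular measures on the closed disk. To our knowledge it has remained open whether Rakhmanov's condition suffices on a general curve, even on an ellipse. We show that it suffices on every rectifiable curve.

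Throughout, $K\subset\CC$ is a compact connected set with more than one point, and $\Omega=\widehat\CC\setminus K$ is connected. Let $\Phi$ be the conformal map of $\Omega$ onto $\{|t|>1\}\cup\{\infty\}$ with $\Phi(z)=z/c+O(1)$, where $c=\capa K$ is the logarithmic capacity. We say that $\mu$ is \emph{essentially supported on $K$} if the set
\[
Z=\supp\mu\setminus K
\]
has no accumulation point outside $K$. The functions of the second kind are
\[
q_n(\lambda)=\int\frac{\overline{p_n(z)}}{\lambda-z}\,d\mu(z).
\]

\begin{thm}\label{thm:main}
Suppose that $\Gamma=\partial K$ has finite length, and let $ds$ be length measure on $\Gamma$. Suppose that $\mu$ is essentially supported on $K$ and that
\[
d\mu=w\,ds+d\mu_s,\qquad \mu_s\perp ds,\qquad w>0\ \text{a.e. on }\Gamma.
\]
Then
\begin{equation}\label{eq:ratio}
a_n\to\capa K,\qquad \frac{p_{n+1}}{p_n}\to\Phi,\qquad p_nq_n\to\frac{\Phi'}{\Phi},
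\end{equation}
the last two limits being uniform on compact subsets of $\CC\setminus(K\cup Z)$. Moreover, $|p_n|^2d\mu$ converges weak* to the equilibrium measure $\omega$ of $K$.
\end{thm}

Here length means one-dimensional Hausdorff measure. Our second result needs no regularity of the boundary.

\begin{thm}\label{thm:domain}
Let $U\subset\CC$ be a bounded connected open set, and let $K$ be the complement of the unbounded component of $\CC\setminus\overline U$. Suppose that $\mu$ is essentially supported on $K$, and that for each compact $L\subset U$ there is $C_L$ with
\begin{equation}\label{eq:bpe}
\max_L|u|\le C_L\|u\|_{L^2(\mu)}\quad\text{for all polynomials }u.
\end{equation}
Then \eqref{eq:ratio} holds. In particular, it holds for area measure on $U$.
\end{thm}

\begin{rem}
In Theorem \ref{thm:main}, $K$ may be a rectifiable Jordan arc, a tree of finite length, or the closed region bounded by a rectifiable Jordan curve. The measure $\mu_s$ may charge the interior of $K$, and no Blaschke condition is placed on $Z$. The theorems of Rakhmanov and Denisov are special cases and are not used in the proof.
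\end{rem}

\begin{rem}
For area measure, \eqref{eq:ratio} follows from strong asymptotics when these are available. This is the case for smooth boundaries \cite{Su} and for piecewise analytic boundaries without cusps \cite{St}; see also \cite{BS}. We know of no earlier result covering all Jordan domains.
\end{rem}

Our starting point is the work of Tang, Wang and Zheng \cite{TWZ} on semicommutators of Toeplitz operators. They integrate by parts with the Cauchy formula, which expresses a semicommutator through $\dbar$ of its symbol, and then compute the limit of its trace. The present problem has this form. Let $P_n$ be the projection of $L^2(\mu)$ onto the polynomials of degree less than $n$, and set $T_g^{(n)}=P_ngP_n$ and $H^{(n)}_g=(I-P_n)gP_n$. Then $H_z^{(n)}$ has rank one, and
\begin{equation}\label{eq:semi}
\Tr\big(T^{(n)}_{\bar z}T^{(n)}_z-T^{(n)}_{|z|^2}\big)=-\|H^{(n)}_z\|^2=-a_n^2 .
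\end{equation}
Integration by parts writes a matrix entry $\la gu,p_n\ra$ as a contour integral of $g\,u\,q_n$ plus an integral of $u\,q_n$ against $\dbar g$ (Lemma \ref{lem:cauchy}). We show that every limit $F$ of the relevant products $u_nq_n$ satisfies
\begin{equation}\label{eq:key}
\|(F\circ\Phi^{-1})\,(\Phi^{-1})'\|_{H^1}\le\lim\|u_n\|_{L^2(\mu)}.
\end{equation}
The limits \eqref{eq:ratio} then follow from the case of equality. Inequality \eqref{eq:key} plays the part that the reflectionless property plays in Remling's work \cite{Rem}.

Section \ref{sec:prelim} reduces \eqref{eq:ratio} to \eqref{eq:key}. Theorem \ref{thm:domain} is proved first, in Section \ref{sec:domain}, because there $\dbar g$ can be placed inside $U$ and its contribution tends to zero. On a curve the corresponding boundary term survives and has to be estimated with the sharp constant. This is done in Section \ref{sec:curve}, and Theorem \ref{thm:main} follows in Section \ref{sec:rect}. Section \ref{sec:appl} contains applications and examples. Two facts from function theory are proved in the appendices.

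\section{Preliminaries}\label{sec:prelim}

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$, and $\|u\|_B=\|1_Bu\|$. Put $\Psi=\Phi^{-1}$, so that $\Psi(t)=ct+O(1)$. The symbol $\oint$ denotes integration over a large positively oriented circle, and $dA$ is area measure. The Hardy space $H^1$ is that of $\{|t|>1\}\cup\{\infty\}$, with norm $\|f\|_1=\frac1{2\pi}\int_\TT|f|\,d\theta$.

All measures have compact support. The total variation of a complex measure $\sigma$ is $\|\sigma\|_M$, and its Cauchy transform is $\widehat\sigma(\lambda)=\int(\lambda-z)^{-1}d\sigma(z)$. For a polynomial $u$,
\begin{equation}\label{eq:mult}
u(\lambda)\widehat\sigma(\lambda)=\widehat{u\sigma}(\lambda)+\int\frac{u(\lambda)-u(z)}{\lambda-z}\,d\sigma(z).
\end{equation}
Set $\sigma_n=\overline{p_n}\,\mu$. Then $q_n=\widehat{\sigma_n}=\kappa_n^{-1}\lambda^{-n-1}(1+O(1/\lambda))$ near infinity. We use repeatedly that the orthonormal sequence $(\overline{p_n})$ tends to zero weakly in $L^2(\mu)$. Note also that $a_{n+1}=\la zp_n,p_{n+1}\ra$ is bounded. From now on $\mu$ is essentially supported on $K$.

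\begin{defn}\label{def:test}
A \emph{test sequence} is one of the three sequences
\[
u_n=p_{n-1},\qquad u_n=p_n,\qquad u_n=a_{n+1}p_{n+1},
\]
restricted to an infinite set of indices along which $\|u_n\|$ converges and the measures $\eta_n=u_n\sigma_n$ converge weak* to some $\eta$. Put $b=0$ in the first two cases and $b=1$ in the third, and define
\[
F=\widehat\eta+b,\qquad f=(F\circ\Psi)\,\Psi'.
\]
\end{defn}

Since $\|\eta_n\|_M\le\|u_n\|$ is bounded, every infinite set of indices contains such a set.

\begin{lem}\label{lem:test}
For a test sequence the following hold.
\begin{itemize}
\item[(1)] The last term of \eqref{eq:mult}, for $u=u_n$ and $\sigma=\sigma_n$, equals $b$. Thus $u_nq_n=\widehat{\eta_n}+b$.
\item[(2)] $|\eta_n|(L)\to0$ for every compact $L\subset\Omega$. Hence $\eta$ is supported in $K$, the function $F$ is holomorphic in $\Omega$, and $u_nq_n\to F$ locally uniformly in $\Omega\setminus Z$.
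\end{itemize}
\end{lem}

\begin{proof}
The difference quotient of $u_n$ is a polynomial in $z$ of degree at most $n$, and its coefficient of $z^n$ is $b\kappa_n$. This gives (1). The set $L$ contains finitely many points of $\supp\mu$, and $p_n\to0$ at each of them by weak convergence. So $|\eta_n|(L)\le\|u_n\|\,\|p_n\|_L\to0$.
\end{proof}

\begin{lem}\label{lem:criterion}
Suppose that every test sequence satisfies $f\in H^1$ and $\|f\|_1\le\lim\|u_n\|$. Then \eqref{eq:ratio} holds.
\end{lem}

\begin{proof}
If $h\in H^1$, then $|h(\infty)|\le\|h\|_1$. Equality forces $h$ to have constant argument on $\TT$, and so to be constant.

Take $u_n=p_{n-1}$ along indices with $a_n\to a$. Then $F=a\lambda^{-2}+O(\lambda^{-3})$, so $t^2f(t)$ has the value $a/c$ at infinity. Hence $a\le c$.

Take $u_n=a_{n+1}p_{n+1}$ along indices with $a_{n+1}\to a$. Then $F(\infty)=1$ and $f(\infty)=c$, while $\|f\|_1\le a$. Hence $a\ge c$. It follows that $a_n\to c$. We are then in the case of equality, so $f\equiv c$ and $p_{n+1}q_n\to\Phi'$.

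Take $u_n=p_n$. Then $tf(t)$ equals $1$ at infinity and has norm at most $1$. So $f=1/t$ and $p_nq_n\to\Phi'/\Phi$.

These limits do not depend on the subsequence. Dividing one by the other gives $p_{n+1}/p_n\to\Phi$.
\end{proof}

\begin{lem}\label{lem:dual}
Let $f$ be holomorphic in $\{|t|>1\}\cup\{\infty\}$. If $\big|\frac1{2\pi i}\oint Yf\,dt\big|\le M\max_\TT|Y|$ for all Laurent polynomials $Y$, then $f\in H^1$ and $\|f\|_1\le M$.
\end{lem}

\begin{proof}
By the Riesz representation theorem, the Laurent coefficients of $f$ are the Fourier coefficients of a measure on $\TT$ of total variation at most $M$. The function $f$ is the Poisson integral of that measure.
\end{proof}

We next state the results on singular integrals that we need. They are not used in Section \ref{sec:domain}.

\begin{thm}[Calder\'on \cite{Ca}]\label{thm:calderon}
There are absolute constants $\delta_0\in(0,1/2)$ and $C$ with the following property. Let $\Lambda$ be the graph of a $\delta$-Lipschitz function, $\delta\le\delta_0$, oriented from left to right. For $v\in L^2(\Lambda)$ the Cauchy integral
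\[
\Ca v(\lambda)=\frac1{2\pi i}\int_\Lambda\frac{v(\zeta)\,d\zeta}{\zeta-\lambda}
\]
has nontangential limits $\Ca_+v$ from above and $\Ca_-v$ from below almost everywhere, and
\begin{equation}\label{eq:pyth}
\Ca_+v-\Ca_-v=v,\qquad \|\Ca_+v\|_2^2+\|\Ca_-v\|_2^2\le(1+C\delta)\|v\|_2^2 .
\end{equation}
\end{thm}

For the inequality, write $\Ca_\pm=\frac12(S\pm I)$ and use the parallelogram law. The expansion of $S$ in Calder\'on commutators gives $\|S\|\le1+C\delta$.

For a complex measure $\eta$ put
\[
\eta^\sharp(\xi)=\sup_{r>0}\Big(\Big|\int_{|z-\xi|>r}\frac{d\eta(z)}{\xi-z}\Big|+\frac{|\eta|(B(\xi,r))}{r}\Big).
\]
Splitting the integral at $|z-\xi|=2|\lambda-\xi|$ shows that
\begin{equation}\label{eq:cone}
|\widehat\eta(\lambda)|\le C_\alpha\,\eta^\sharp(\xi)\qquad\text{if }\dist(\lambda,\supp\eta)\ge\alpha|\lambda-\xi|>0.
\end{equation}

\begin{thm}[\cite{NTV,CMM,To1}; see {\cite[Chapters 2--4 and 6]{To2}}]\label{thm:weak}
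Let $\nu$ be a positive measure with $\nu(B(z,r))\le C_0r$ for all $z$ and $r$, whose truncated Cauchy transforms have norm at most $C_0$ on $L^2(\nu)$. Then, for every complex measure $\eta$,
\begin{equation}\label{eq:weak}
\nu\{\eta^\sharp>y\}\le C\|\eta\|_M/y\qquad(y>0),
\end{equation}
where $C$ depends only on $C_0$. Moreover:
\begin{itemize}
\item[(1)] length measure on the boundary of a bounded Lipschitz domain is such a measure;
\item[(2)] every continuum $L$ supports such a measure with $C_0=1$ and $\nu(L)\ge c_0\diam L$, where $c_0>0$ is absolute.
\end{itemize}
\end{thm}

Part (2) is Tolsa's characterization of analytic capacity, together with the fact that a continuum has analytic capacity at least a quarter of its diameter.

Let $D$ be a bounded simply connected Lipschitz domain and $\psi$ a conformal map of the unit disk onto $D$. The Smirnov class $E^p(D)$ consists of the $G$ for which $(G\circ\psi)(\psi')^{1/p}$ lies in $H^p$ of the disk \cite[Chapter 10]{Du}. If $|\eta|(D)=0$, then \eqref{eq:cone} and \eqref{eq:weak} show that the nontangential maximal function of $\widehat\eta$ in $D$ lies in weak $L^1(\partial D)$. Consequently
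\begin{equation}\label{eq:half}
\widehat\eta\in E^{1/2}(D),\qquad\int_{\partial D}|\widehat\eta|^{1/2}ds\le C_D\|\eta\|_M^{1/2}.
\end{equation}

\section{Ratio Asymptotics on Domains}\label{sec:domain}

The following is our version of the integration by parts in \cite[Section 3]{TWZ}.

\begin{lem}\label{lem:cauchy}
Let $g\in C^1(\CC)$ be holomorphic outside a compact set, and let $u$ be a polynomial. Then
\begin{equation}\label{eq:parts}
\la gu,p_n\ra=\frac1{2\pi i}\oint g\,u\,q_n\,d\lambda-\frac1\pi\int_\CC\dbar g\;u\,q_n\,dA .
\end{equation}
\end{lem}

\begin{proof}
Apply the Cauchy--Green formula to $gu$ on a large disk, integrate against $\sigma_n$, and use Fubini's theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:domain}]
Choose nondegenerate continua $L_1\subset L_2\subset\cdots$ in $U$ that exhaust $U$. Let $\Phi_j$ be the normalized exterior conformal map of $L_j$. Let $\gamma_j=\log|\Phi_j|$, extended by zero to a continuous subharmonic function on $\CC$. For $\zeta\in L_j$, Koebe's growth theorem applied to $t\mapsto\capa(L_j)/(\Phi_j^{-1}(1/t)-\zeta)$ gives
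\[
\dist(z,L_j)\ge\capa(L_j)\,\frac{(|\Phi_j(z)|-1)^2}{|\Phi_j(z)|}.
\]
Hence $\epsilon_j=\max_{\overline U}\gamma_j\to0$. Since $\partial K\subset\overline U$, the maximum principle gives $\gamma_j\le\epsilon_j$ on $K$ and $0\le\gamma_j-\log|\Phi|\le\epsilon_j$ on $\Omega$. In particular $\Phi_j/\Phi\to1$ locally uniformly in $\Omega$.

Fix a test sequence, a Laurent polynomial $Y$, and $j$. Choose $\epsilon>0$ with $\{0<\gamma_j\le\epsilon\}\subset U$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on $[\epsilon,\infty)$. Then $g=\chi(\gamma_j)Y(\Phi_j)$, extended by zero, is smooth on $\CC$, and $\dbar g$ has compact support in $U$.

By \eqref{eq:bpe}, the $u_n$ are uniformly bounded on $\supp\dbar g$. The measures $\sigma_n$ are bounded and tend to zero weak*. As the Cauchy kernel can be approximated in $L^1_{\rm loc}$ by continuous functions, $q_n\to0$ in $L^1_{\rm loc}(dA)$. So the last term of \eqref{eq:parts}, with $u=u_n$, tends to zero. In the limit,
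\[
\Big|\frac1{2\pi i}\oint Y(\Phi_j)F\,d\lambda\Big|=\Big|\int_Kg\,d\eta\Big|\le\lim\|u_n\|\cdot\max_{1\le|t|\le e^{\epsilon_j}}|Y(t)|.
\]
Let $j\to\infty$ and substitute $\lambda=\Psi(t)$. Lemma \ref{lem:dual} gives $f\in H^1$ and $\|f\|_1\le\lim\|u_n\|$, and Lemma \ref{lem:criterion} gives \eqref{eq:ratio}. Area measure on $U$ satisfies \eqref{eq:bpe} by the mean value property.
\end{proof}

\section{Integration by Parts on a Curve}\label{sec:curve}

In this section and the next we assume the hypotheses of Theorem \ref{thm:main}. The goal here is Lemma \ref{lem:piece}, which bounds the boundary values of $F$ on nearly flat pieces of $\Gamma$.

We recall some facts from \cite[Chapters 4, 6 and 10]{Po}. Since $\Gamma$ has finite length, $\Psi'\in H^1$. The map $\Psi$ extends continuously to $\TT$, is absolutely continuous there, and $\Psi(\TT)=\Gamma$. For measurable $h\ge0$,
\begin{equation}\label{eq:area}
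\int_\TT h\,|\Psi'|\,d\theta=\int_\Gamma\sum_{t\in\Psi^{-1}(\xi)}h(t)\,ds(\xi).
\end{equation}
In particular, images and preimages of null sets are null. The equilibrium measure $\omega$ is the image of $d\theta/2\pi$.

Call $t\in\TT$ \emph{regular} if $\Psi'$ has a finite nonzero nontangential limit at $t$, and put $\nn(t)=t\Psi'(t)/|\Psi'(t)|$. Almost every $t$ is regular. At such a point, every cone with vertex $\Psi(t)$, axis $\nn(t)$ and half-opening less than $\pi/2$ lies in $\Omega$ near its vertex, and $\Phi\to t$ within it. Hence two regular points with the same image have opposite normals. So almost every point of $\Gamma$ has one or two preimages, all regular.

The next lemma is the usual sawtooth construction.

\begin{lem}\label{lem:decomp}
Let $0<\delta\le\delta_0$ and let $O\subset\CC$ be open. Up to a null set, $\Gamma\cap O$ is a countable disjoint union of compact sets $E$, called \emph{pieces}. After a rotation and a translation, each piece has the following properties.
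\begin{itemize}
\item[(1)] $\mu|_E=w\,ds$, and $m\le w\le(1+\delta)m$ on $E$ for some constant $m>0$.
\item[(2)] Either every $\xi\in E$ has exactly one preimage $t_+$, or every $\xi\in E$ has exactly two, $t_+$ and $t_-$. They are regular, and $\nn(t_\pm)$ makes an angle less than $\delta/4$ with $\pm i$.
\item[(3)] There is $r>0$ with $0\in E\subset\overline{B(0,r)}$. For each sign occurring in (2) there is a $\delta$-Lipschitz function $A_\pm$ whose graph contains $E$, such that the Lipschitz domain
\[
D_\pm=\{x+iy:\ |x|<2r,\ \pm A_\pm(x)<\pm y<4r\}
\]
satisfies $\overline{D_\pm}\setminus E\subset\Omega$. If both signs occur, then $D_+\cap D_-=\emptyset$.
\end{itemize}
\end{lem}

\begin{proof}
Discard a null set that carries $\mu_s|_\Gamma$ and contains the points where $w=0$ or some preimage is not regular. Sort the remaining points by the number of preimages, the approximate direction of a normal, and the size of $w$. This gives countably many measurable sets satisfying (1) and (2).

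Let $V=\{x+iy:y>\delta|x|/2\}$. By (2), $\pm V$ lies in a cone about $\nn(t_\pm)$ of half-opening less than $\pi/2$. After sorting further, we may therefore assume that there is an integer $k$ with
\[
\xi\pm\big(V\cap B(0,1/k)\big)\subset\Omega
\]
for all points $\xi$ of the set and all signs that occur. Put $r=1/(10k)$. Exhaust each set, up to a null set, by disjoint compact sets $E$ of diameter at most $r$, and translate so that $0\in E$.

No point of $E$ lies in the cone of another. So $|\im(\xi-\xi')|\le\frac\delta2|\re(\xi-\xi')|$ on $E$. Define
\[
A_+(x)=\min_{\xi\in E}\big(\im\xi+\delta|x-\re\xi|\big),\qquad A_-(x)=\max_{\xi\in E}\big(\im\xi-\delta|x-\re\xi|\big).
\]
Both graphs contain $E$, and $A_-\le A_+$. A point of $\overline{D_\pm}\setminus E$ lies in $\xi\pm V$ for some $\xi\in E$, at distance less than $6r$ from $\xi$. Hence it lies in $\Omega$.
\end{proof}

Fix a piece $E$, and write $D=D_+$ and $A=A_+$. The points of $Z$ may accumulate on $E$ through $D$, so we define boundary values by moving them across the graph. For $z=x+iy\in D$ put $h(z)=y-A(x)$ and $z^*=z-2ih(z)$. For $z\notin D$ put $z^*=z$. Let $\sigma^*$ be the image of a measure $\sigma$ under $z\mapsto z^*$; it has no mass in $D$. For $\xi\in E$ define
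\[
R\sigma(\xi)=\int_D\Big(\frac1{\xi-z}-\frac1{\xi-z^*}\Big)d\sigma(z),\qquad B\sigma=\widehat{\sigma^*}+R\sigma ,
\]
where $\widehat{\sigma^*}$ stands for the nontangential limit from $D$.

\begin{lem}\label{lem:B}
The operators $R$ and $B$ have the following properties.
\begin{itemize}
\item[(1)] $\int_E|R\sigma|\,ds\le2\pi(1+C\delta)|\sigma|(D)$ and $\int_E|B\sigma|^{1/2}ds\le C_D\|\sigma\|_M^{1/2}$.
\item[(2)] For a test sequence, $u_nB\sigma_n=B\eta_n+b$ almost everywhere on $E$.
\item[(3)] $B(\sigma_n|_{\CC\setminus E})\to0$ in measure on $E$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\xi=x'+iA(x')$ and $z=x+iy\in D$. Both $|\xi-z|^2$ and $|\xi-z^*|^2$ are at least $(1-\delta)\big((x-x')^2+h(z)^2\big)$. Therefore
\[
\Big|\frac1{\xi-z}-\frac1{\xi-z^*}\Big|\le\frac1{1-\delta}\cdot\frac{2h(z)}{(x-x')^2+h(z)^2}.
\]
Integrating in $x'$ gives the first bound in (1). The second follows from it and \eqref{eq:half}.

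If $\sigma$ vanishes near $E$, then so does $\sigma^*$, and $B\sigma=\widehat\sigma$ on $E$. If $\sigma$ is supported in $E$, then $B\sigma$ is the boundary value of $\widehat\sigma$ from $D$. In both cases \eqref{eq:mult} holds on $E$ with $B$ in place of the Cauchy transform. Since $E$ is compact, every measure is a limit in total variation of sums of measures of these two kinds. By (1), the identity holds for all measures, and (2) follows from Lemma \ref{lem:test}.

For (3), let $N_\epsilon=\{0<\dist(\cdot,E)\le\epsilon\}$. The part of $\sigma_n$ on $N_\epsilon$ has total variation at most $\mu(N_\epsilon)^{1/2}$, which tends to zero with $\epsilon$. By (1), its image under $B$ is small in measure, uniformly in $n$. The part of $\sigma_n$ at distance greater than $\epsilon$ from $E$ has Cauchy transform tending to zero at each point of $E$, by weak convergence.
\end{proof}

Write $E^\epsilon$ for the open $\epsilon$-neighborhood of $E$.

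\begin{lem}\label{lem:piece}
For a test sequence and a piece $E$, the function $F$ has nontangential limits $F_\pm$ from $D_\pm$ almost everywhere on $E$. For every $\epsilon>0$,
\begin{equation}\label{eq:piece}
\frac1{2\pi}\sum_\pm\int_E|F_\pm|\,ds\le(1+C\delta)\liminf\|u_n\|_{E^\epsilon}\|p_n\|_{E^\epsilon}.
\end{equation}
The sum runs over the signs that occur, and $C$ is absolute.
\end{lem}

\begin{proof}
The limits exist by \eqref{eq:half}, because $\eta$ is supported in $K$. The set $\overline{D_\pm}\setminus E^\epsilon$ is compact in $\Omega$, so Lemma \ref{lem:test} gives
\begin{equation}\label{eq:local}
|\eta_n|(D_\pm\setminus E^\epsilon)\to0\qquad\text{for every }\epsilon>0.
\end{equation}

Let $\tau$ be the unit tangent of the graph of $A_+$, and set
\[
\tilde u_n=u_n1_E,\qquad v_n=\overline{p_n}\,w\,\bar\tau\,1_E .
\]
The Cauchy transform of $\sigma_n|_E$ is then $-2\pi i\,\Ca v_n$. By Lemma \ref{lem:decomp}(1), the norms in $L^2(ds)$ satisfy
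\begin{equation}\label{eq:norms}
\|\tilde u_n\|_2^2\le m^{-1}\|u_n\|_E^2,\qquad\|v_n\|_2^2\le(1+\delta)m\|p_n\|_E^2 .
\end{equation}

On $D=D_+$ consider the holomorphic functions
\[
G_n=\widehat{\eta_n^*}+b+2\pi i\,\Ca\tilde u_n\cdot\Ca v_n .
\]
By \eqref{eq:half} and the Cauchy--Schwarz inequality they are bounded in $E^{1/4}(D)$. We have $|z-z^*|\le4\dist(z,E)$, so \eqref{eq:local} implies $\eta_n^*\to\eta$ weak*. At each point of $D$, $\Ca\tilde u_n$ is bounded and $\Ca v_n\to0$. Hence $G_n\to F$ in $D$.

Now we compute the boundary values on $E$. Write $o(1)$ for a sequence tending to zero in measure. Lemma \ref{lem:B}(3) gives $B\sigma_n=-2\pi i\,\Ca_+v_n+o(1)$. Since $u_n$ is bounded in $L^2(E,ds)$, we also have $u_n\cdot o(1)=o(1)$. By Lemma \ref{lem:B}(2) and the jump formula in \eqref{eq:pyth},
\begin{align*}
G_n&=u_nB\sigma_n-R\eta_n+2\pi i\,\Ca_+\tilde u_n\cdot\Ca_+v_n\\
&=-2\pi i\,(\tilde u_n-\Ca_+\tilde u_n)\,\Ca_+v_n-R\eta_n+o(1)\\
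&=2\pi i\,\Ca_-\tilde u_n\cdot\Ca_+v_n-R\eta_n+o(1).
\end{align*}
The first two terms of the last line are bounded in $L^1(E)$. Lemma \ref{lem:KO} in Appendix II therefore yields
\begin{equation}\label{eq:plus}
\frac1{2\pi}\int_E|F_+|\,ds\le\liminf\Big(\|\Ca_-\tilde u_n\|_2\|\Ca_+v_n\|_2+(1+C\delta)|\eta_n|(D_+)\Big).
\end{equation}

If the second sign occurs, repeat the argument on $D_-$. Reflect in the graph of $A_-$ and use $G_n=\widehat{\eta_n^*}+b-2\pi i\,\Ca\tilde u_n\cdot\Ca v_n$. Since $\tilde u_n+\Ca_-\tilde u_n=\Ca_+\tilde u_n$, we obtain
\begin{equation}\label{eq:minus}
\frac1{2\pi}\int_E|F_-|\,ds\le\liminf\Big(\|\Ca_+\tilde u_n\|_2\|\Ca_-v_n\|_2+(1+C\delta)|\eta_n|(D_-)\Big).
\end{equation}

By the Cauchy--Schwarz inequality, \eqref{eq:pyth} and \eqref{eq:norms},
\[
\|\Ca_-\tilde u_n\|_2\|\Ca_+v_n\|_2+\|\Ca_+\tilde u_n\|_2\|\Ca_-v_n\|_2\le(1+C\delta)\|u_n\|_E\|p_n\|_E .
\]
The domains $D_\pm$ are disjoint from each other and from $E$. So \eqref{eq:local} gives
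\[
\sum_\pm|\eta_n|(D_\pm)\le\|u_n\|_{E^\epsilon\setminus E}\|p_n\|_{E^\epsilon\setminus E}+o(1).
\]
Add \eqref{eq:plus} and \eqref{eq:minus} and apply the Cauchy--Schwarz inequality once more. This proves \eqref{eq:piece}.
\end{proof}

\begin{rem}
The product $\Ca\tilde u_n\cdot\Ca v_n$ does not affect the limit inside $D_\pm$. Its role is to replace $u_n$ on the boundary by the half $\Ca_\mp\tilde u_n$. Without it we would lose a factor $\sqrt2$ on arcs, where both sides face $\Omega$.
\end{rem}

\section{The Rectifiable Case}\label{sec:rect}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Fix a test sequence, an open set $O$, and $\delta\le\delta_0$. Decompose $\Gamma\cap O$ by Lemma \ref{lem:decomp}. Finitely many pieces have disjoint $\epsilon$-neighborhoods inside $O$ when $\epsilon$ is small. Summing \eqref{eq:piece} over them, and then over all pieces, gives
\begin{equation}\label{eq:sum}
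\frac1{2\pi}\sum_E\sum_\pm\int_E|F_\pm|\,ds\le(1+C\delta)\liminf\|u_n\|_O\|p_n\|_O .
\end{equation}

For $\xi\in E$, the map $\Psi$ sends the radius ending at $t_\pm$ to a curve tangent to $\nn(t_\pm)$ at $\xi$. This curve approaches $\xi$ nontangentially within $D_\pm$. Hence, for almost every $\xi$, the function $f$ has the radial limit $F_\pm(\xi)\Psi'(t_\pm)$ at $t_\pm$. Use \eqref{eq:area} in \eqref{eq:sum} and let $\delta\to0$. We get
\begin{equation}\label{eq:global}
\frac1{2\pi}\int_{\TT\cap\Psi^{-1}(O)}|f|\,d\theta\le\liminf\|u_n\|_O\|p_n\|_O .
\end{equation}

Now take $O=\CC$ and one fixed $\delta$. By \eqref{eq:sum}, the function $\rho$ that equals $|F_+|+1$ on each piece is integrable on $\Gamma$. It bounds the limit of $|\widehat\eta|$ along the normal $\nn(t_+)$ almost everywhere. Proposition \ref{prop:E1} in Appendix I shows that $(\widehat\eta\circ\Psi)\Psi'\in H^1$. As $\Psi'\in H^1$, also $f\in H^1$. By \eqref{eq:global}, $\|f\|_1\le\lim\|u_n\|$. Lemma \ref{lem:criterion} gives \eqref{eq:ratio}.

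Finally let $u_n=p_n$, so that $f=1/t$. Then \eqref{eq:global} reads
\[
\omega(O)\le\liminf\int_O|p_n|^2d\mu
\]
for every open $O$, along any subsequence for which $|p_n|^2d\mu$ converges weak*. All these measures are probability measures, so the limit is $\omega$.
\end{proof}

\section{Applications and Examples}\label{sec:appl}

In the two corollaries $\mu$ satisfies the hypotheses of Theorem \ref{thm:main} or of Theorem \ref{thm:domain}. For a polynomial $g$ write
\[
g(\Psi(t))=\sum_{k\in\mathbb Z}g_kt^k,\qquad|t|>1.
\]
The first corollary extends the limit of \eqref{eq:semi} to all polynomial symbols.

\begin{cor}\label{cor:trace}
Let $g$ and $h$ be polynomials. For each $k\in\mathbb Z$ we have $\la gp_{n-k},p_n\ra\to g_k$. In particular, every diagonal of the Hessenberg matrix of multiplication by $z$ converges to the corresponding Laurent coefficient of $\Psi$. Moreover,
\begin{equation}\label{eq:trace}
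\lim_{n\to\infty}\Tr\big(T^{(n)}_{\bar h}T^{(n)}_g-T^{(n)}_{\bar hg}\big)=-\sum_{k\ge1}k\,\overline{h_k}\,g_k .
\end{equation}
\end{cor}

\begin{proof}
By \eqref{eq:parts} and \eqref{eq:ratio},
\[
\la gp_{n-k},p_n\ra=\frac1{2\pi i}\oint g\,\frac{p_{n-k}}{p_n}\,p_nq_n\,d\lambda\to\frac1{2\pi i}\oint g\,\Phi^{-k-1}\Phi'\,d\lambda=g_k .
\]
The trace equals $-\sum_{j<n\le l}\la gp_j,p_l\ra\overline{\la hp_j,p_l\ra}$. Only pairs with $l-j\le\deg g$ contribute, and for large $n$ there are $k$ pairs with $l-j=k$.
\end{proof}

Let $\tilde g$ and $\tilde h$ be the bounded harmonic functions in $\Omega$ with boundary values $g$ and $h$. The right side of \eqref{eq:trace} equals $\frac1{2\pi i}\int_\Omega\partial\bar{\tilde h}\wedge\dbar\tilde g$. This has the form of the limit in \cite[Theorem 1.1]{TWZ}, with the disk replaced by $\Omega$.

\begin{cor}
A compact subset of $\CC\setminus(K\cup Z)$ contains no zero of $p_n$ when $n$ is large. Each point of $Z$ attracts exactly one zero.
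\end{cor}

\begin{proof}
The first claim follows from $p_nq_n\to\Phi'/\Phi$. Let $\Delta\subset\Omega$ be a closed disk centered at $z_0\in Z$ that contains no other point of $Z$. The holomorphic functions $(z-z_0)q_np_n$ converge on $\Delta$ to $(z-z_0)\Phi'/\Phi$. So $p_n$ has at most one zero in $\Delta$ for large $n$. The number of zeros is eventually constant, because $p_{n+1}/p_n\to\Phi$ on $\partial\Delta$. If it were zero, this convergence would extend to $\Delta$ and give $|p_n(z_0)|\to\infty$. But $p_n(z_0)\to0$.
\end{proof}

\begin{exam}
Let $\Gamma$ be an ellipse with semiaxes $\alpha$ and $\beta$, and let $\zeta\in\Gamma$. The weight $w(z)=\exp(-1/|z-\zeta|)$ violates Szeg\H{o}'s condition. Theorem \ref{thm:main} gives $a_n\to(\alpha+\beta)/2$. This remains true after adding any finite measure on the closed region bounded by $\Gamma$. Theorem \ref{thm:domain} gives \eqref{eq:ratio} for the Bergman polynomials of the von Koch snowflake, and of Jordan domains whose boundary has positive area.
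\end{exam}

\begin{exam}
Connectedness cannot be omitted. For the equilibrium measure of $[-2,-1]\cup[1,2]$, the even and odd subsequences of $(a_n)$ have different limits, namely $1/2$ and $3/2$.
\end{exam}

We do not treat disconnected sets here. We also do not know whether Theorem \ref{thm:main} holds on nonrectifiable curves, with harmonic measure in place of length.

\section{Appendix I: Cauchy Transforms with Integrable Boundary Values}

On a general rectifiable curve the Cauchy transform need not satisfy a weak type estimate with respect to length. So Smirnov's theorem cannot be applied directly to pass from boundary values to $H^1$. We use instead a local estimate in the spirit of Vitushkin's approximation scheme, together with Theorem \ref{thm:weak}(2).

\begin{prop}\label{prop:E1}
Suppose that $\Gamma=\partial K$ has finite length, that $\eta$ is a complex measure on $K$, and that $\rho\in L^1(\Gamma,ds)$. Assume that almost every $\xi\in\Gamma$ has a regular preimage $t$ with
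\begin{equation}\label{eq:normal}
\limsup_{y\downarrow0}|\widehat\eta(\xi+y\nn(t))|\le\rho(\xi).
\end{equation}
Then $(\widehat\eta\circ\Psi)\Psi'\in H^1$.
\end{prop}

\begin{proof}
All constants in this proof are absolute. Let $0<d<\diam\Gamma/20$ and $\xi_0\in\Gamma$, and put
\[
I(\xi_0)=\frac1d\int_{\Gamma\cap B(\xi_0,10d)}\rho\,ds+\int\frac{d^2}{(d+|z-\xi_0|)^3}\,d|\eta|(z).
\]
We claim that
\begin{equation}\label{eq:LE}
|\widehat\eta(\lambda)|\le CI(\xi_0)\qquad\text{if }|\lambda-\xi_0|\le5d\text{ and }\dist(\lambda,K)\ge d.
\end{equation}
Write $I=I(\xi_0)$; we may assume $I>0$. Split $\eta=\eta'+\eta''$, where $\eta'$ is the restriction of $\eta$ to $B(\xi_0,10d)$. Then $\|\eta'\|_M\le CdI$. If $\ell$ is the first-order Taylor polynomial of $\widehat{\eta''}$ at $\xi_0$, then $|\widehat{\eta''}-\ell|\le CI$ on $\overline{B(\xi_0,5d)}$.

Since $\Gamma$ is a continuum, it contains a point $\xi_1$ with $|\xi_1-\xi_0|=3d$. For $j=0,1$ it also contains a continuum $L_j\subset\overline{B(\xi_j,d)}$ of diameter at least $d$. Let $\nu_j$ be the measure on $L_j$ given by Theorem \ref{thm:weak}(2). Its mass is at least $c_0d$, and the growth condition gives $\nu_j\le C\,ds$. By \eqref{eq:weak} and Chebyshev's inequality,
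\[
\nu_j\{(\eta')^\sharp>MI\}+\nu_j\{\rho>MI\}\le Cd/M .
\]
Fix $M$ so large that the right side is less than $c_0d$. Then there is a point $\zeta_j\in L_j$ outside both sets at which \eqref{eq:normal} holds.

For small $y$, the point $\zeta_j+y\nn(t)$ has distance at least $y/2$ from $K$. So \eqref{eq:cone} bounds $\widehat{\eta'}$ by $CI$ there. Together with \eqref{eq:normal} this gives $|\ell(\zeta_j)|\le CI$. As $|\zeta_0-\zeta_1|\ge d$, it follows that $|\ell|\le CI$ on $\overline{B(\xi_0,5d)}$. Finally, $|\widehat{\eta'}(\lambda)|\le\|\eta'\|_M/d\le CI$ for $\lambda$ as in \eqref{eq:LE}. This proves the claim.

Take a grid of closed squares of side $d$, and let $K_d$ be the union of those at distance less than $d$ from $K$. The oriented boundary $\partial K_d$ is a cycle of grid edges that winds once around each point of $K$. On it, $d\le\dist(\cdot,K)\le3d$. For each edge $e$ of $\partial K_d$ choose $\xi_e\in\Gamma$ within $4d$ of all points of $e$. The disks $B(\xi_e,10d)$ have bounded overlap, and $\sum_ed^3(d+|z-\xi_e|)^{-3}\le C$ for all $z$. Hence \eqref{eq:LE} gives
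\[
\int_{\partial K_d}|\widehat\eta|\,|d\lambda|\le Cd\sum_eI(\xi_e)\le C\Big(\int_\Gamma\rho\,ds+\|\eta\|_M\Big).
\]
For a Laurent polynomial $Y$, Cauchy's theorem gives
\[
\oint Y\cdot(\widehat\eta\circ\Psi)\Psi'\,dt=\int_{\partial K_d}Y(\Phi)\,\widehat\eta\,d\lambda .
\]
As $d\to0$, $|\Phi|\to1$ uniformly on $\partial K_d$. Lemma \ref{lem:dual} completes the proof.
\end{proof}

\section{Appendix II: A Lemma of Khinchin--Ostrowski Type}

The following is a variant of the classical Khinchin--Ostrowski theorem (see \cite{HJ}).

\begin{lem}\label{lem:KO}
Let $D$ be a bounded simply connected Lipschitz domain, let $0<p\le1$, and let $(G_n)$ be bounded in $E^p(D)$ and converge pointwise in $D$ to $F\in E^p(D)$. Let $E\subset\partial D$ be a Borel set. Suppose that $(\phi_n)$ is bounded in $L^1(E,ds)$ and that $G_n-\phi_n\to0$ in measure on $E$. Then
\[
\int_E|F|\,ds\le\liminf\int_E|\phi_n|\,ds .
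\]
\end{lem}

\begin{proof}
Pass to a subsequence realizing the lower limit. Let $\psi$ map the unit disk conformally onto $D$. Then $|\psi'|$ and $\log|\psi'|$ are integrable on $\TT$. Fix $\epsilon>0$ and put $\ell_n=\log(|G_n\circ\psi|+\epsilon)$ on $\TT$. These functions are bounded below, and
\[
p\,\ell_n\le\log^+\big((|G_n\circ\psi|+\epsilon)^p|\psi'|\big)+\big|\log|\psi'|\big| .
\]
The argument of $\log^+$ is bounded in $L^1(\TT)$, so $(\ell_n)$ is uniformly integrable. We may assume that $\ell_n\to\ell$ weakly in $L^1(\TT)$.

Since $(G_n\circ\psi)(\psi')^{1/p}\in H^p$, the logarithm of its modulus is at most the Poisson integral of $\ell_n+p^{-1}\log|\psi'|$. Let $n\to\infty$ and then take radial limits. We obtain $\log|F\circ\psi|\le\ell$ almost everywhere.

On $E'=\psi^{-1}(E)$ put $\ell_n'=\log(|\phi_n\circ\psi|+\epsilon)$. The same estimate with $p=1$ shows that $(\ell'_n)$ is uniformly integrable. Also $|\ell_n-\ell_n'|\le|G_n-\phi_n|\circ\psi/\epsilon\to0$ in measure. Hence $\ell_n'\to\ell$ weakly in $L^1(E')$. The functional $\ell\mapsto\int_{E'}e^\ell|\psi'|\,d\theta$ is convex and, by Fatou's lemma, lower semicontinuous on $L^1(E')$. So it is weakly lower semicontinuous, and
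\[
\int_E|F|\,ds\le\int_{E'}e^{\ell}|\psi'|\,d\theta\le\liminf\int_E(|\phi_n|+\epsilon)\,ds .
\]
Let $\epsilon\to0$.
\end{proof}

\end{document}
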